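\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rmk}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ma}{\langle\mu\rangle_\alpha}

\title[Integrability of restricted projections]
{Sharp integrability of projections of measures \\ along curves with nonvanishing torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the projections of an $\alpha$-dimensional measure on $\R^d$ onto the osculating $k$-planes of a curve with nonvanishing torsion. When $\alpha>k$ and $\alpha\ge d-k$, we show that they satisfy an averaged $L^p$ estimate if and only if $p<1+\frac1{k(d-\alpha)}$. This settles the integrability problem in every dimension for $k\ge d/2$.
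\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a positive Borel measure supported in the ball $B(0,1)\subset\R^d$. We write $\|\mu\|$ for its mass and, for $0<\alpha<d$,
\[
\ma=\sup_{z\in\R^d,\ \rho>0}\rho^{-\alpha}\mu(B(z,\rho)).
\]
If $\ma<\infty$ and $\alpha>k$, the projection of $\mu$ onto almost every $k$-plane has an $L^2$ density. This is the analytic form of the projection theorems of Marstrand, Kaufman and Mattila. Less integrability can be expected when the planes are confined to a one-parameter family, and the curvature of the family then plays a role.

Let $\gamma:[0,1]\to\R^d$ be a smooth curve with
\begin{equation}\label{torsion}
\det(\gamma'(s),\dots,\gamma^{(d)}(s))\ne0,\qquad s\in[0,1].
\end{equation}
For $1\le k\le d-1$ let $\pi_s$ be the orthogonal projection onto the span of $\gamma'(s),\dots,\gamma^{(k)}(s)$, and let $\pi_s\mu$ be the image of $\mu$. We ask for which $p>1$ the estimate
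\begin{equation}\label{main}
\int_0^1\|\pi_s\mu\|_{L^p}^p\,ds\le C\ma^{p-1}\|\mu\|
\end{equation}
holds. When $k=1$ and $p=2$, the left side is an average of $|\widehat\mu|^2$ over the dilates of the curve $\gamma'$. Averaged decay of $\widehat\mu$ over space curves was studied by Choi, Ham and Lee \cite{CHL}. For $p\ne2$ there is no such reduction to $|\widehat\mu|$.

The effect of $\pi_s$ on Hausdorff dimension is understood. The conjectures of F\"assler and Orponen \cite{FO} in $\R^3$ were proved in \cite{PYZ,GGM,G6}, and Gan, Guo and Wang \cite{GGW} obtained the projection theorem for all $d$ and $k$. For positivity of the measure of the projections we refer to \cite{G6,Ha} in $\R^3$, and to Jeon and Oh \cite{JO} in higher dimensions. The best exponent in \eqref{main} is a finer question. In the plane it is $\frac{3-\alpha}{2-\alpha}$, by work of D\k{a}browski, Orponen and Villa \cite{DOV}. For $d=3$ and $k=2$, Green, Harris and Ou \cite{GHO} proved an $L^{3/2}$ estimate, which corresponds to the critical dimension $\alpha=2$ and yields the sharp Kakeya maximal inequality for $SL_2$ lines (see also \cite{KWZ}). For $k=\alpha=1$, Zahl \cite{Za} proved the sharp discretized estimate in all dimensions. To our knowledge the best exponent has not been determined for any $k\ge2$ when $d\ge4$.

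Let us set
\[
p(k,\alpha)=1+\frac1{k(d-\alpha)}.
\]
Our first result is as follows.

\begin{theorem}\label{thm1}
Let $\gamma$ satisfy \eqref{torsion}, and let $1\le k<\alpha<d$ with $\alpha\ge d-k$. For $p>1$, the estimate \eqref{main} holds for all $\mu$ supported in $B(0,1)$ if and only if $p<p(k,\alpha)$.
\end{theorem}

The condition $\alpha\ge d-k$ is automatic when $k\ge d/2$, so in that case Theorem \ref{thm1} is a complete answer. When $k<d/2$ we do not settle the range $k<\alpha<d-k$. There we prove only that $p<p(k,\alpha)$ is necessary (Proposition \ref{nec}), and that \eqref{main} holds for $p$ close to $1$ (Section \ref{sec:proofs}).

Theorem \ref{thm1} will be deduced from an estimate at the exponent $p(k,\alpha)$ itself, in which $\alpha=k$ is allowed.

\begin{theorem}\label{thm2}
Let $\gamma$ satisfy \eqref{torsion}, $\max(k,d-k)\le\alpha<d$, and $p=p(k,\alpha)$. Then, for $\epsilon>0$, $0<\delta<1$ and $\mu$ supported in $B(0,1)$,
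\begin{equation}\label{disc}
\int_0^1\int_{\pi_s\R^d}\big(\delta^{-k}\pi_s\mu(B(y,\delta))\big)^p\,dy\,ds\le C_\epsilon\,\delta^{-\epsilon}\ma^{p-1}\|\mu\|.
\end{equation}
This fails for every larger $p$.
\end{theorem}

For the moment curve, the case $\alpha=k$ is a Kakeya maximal inequality in the space of jets. For a polynomial $P$, let
\[
T_P=\{(s,y)\in[0,1]\times\R^k:\ |y-(P(s),P'(s),\dots,P^{(k-1)}(s))|\le\delta\}.
\]

\begin{corollary}\label{cor}
Let $d/2\le k\le d-1$. Let $\mathcal F$ be a set of polynomials of degree less than $d$ whose coefficient vectors lie in $B(0,1)$, with at most $(\rho/\delta)^k$ of them in any ball of radius $\rho\ge\delta$. Then
\[
\int\Big(\sum_{P\in\mathcal F}\chi_{T_P}\Big)^{1+\frac1{k(d-k)}}\le C_\epsilon\,\delta^{k-\epsilon}\,\#\mathcal F.
\]
\end{corollary}

\begin{rmk}
The case $k=d-1$ is closely related to the helical maximal theorem, recently proved in all dimensions by Gan, Oh and Shin \cite{GOS}, and may be within reach of their method. Our main concern is with kernels of dimension $d-k\ge2$.
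\end{rmk}

The proof follows the scheme of \cite{CHL}, which builds on Ham and Lee \cite{HL} and Bourgain and Guth \cite{BG}. In that scheme a multilinear estimate relative to a fractal measure is fed into an induction on scales. The measure is rescaled along the curve in some of the variables, while the other variables are frozen. We apply this to the planks on which $\mu$ is too heavy. The multilinear estimate suffices as long as few heavy planks pass through a point. When many do, we first enlarge the planks until the density of $\mu$ drops. Each plank then carries a high frequency function which is positive on most of its mass. These functions add up without cancellation, so the refined decoupling of Guth, Iosevich, Ou and Wang \cite{GIOW} applies. The two ranges meet when $\alpha\ge d-k$. Fractal Kakeya estimates have also been combined with decoupling, for the parabola, by Schippa \cite{Sc}.

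In Section \ref{sec:planks} we state two auxiliary theorems, and in Section \ref{sec:proofs} we derive the positive results from them. Section \ref{sec:nec} contains the example which bounds $p$ from above. The auxiliary theorems are proved in Sections \ref{sec:ind} and \ref{sec:decay}.

Constants may depend on $d,\alpha,\gamma$ and, where it appears, on $\epsilon$. A constant $C$ in an exponent never depends on $\epsilon$. For dyadic $\sigma$, $\cP(\sigma)$ is the set of dyadic intervals $J\subset[0,1]$ of length $\sigma$, and $s_J$ is the left endpoint of $J$.

\section{Measures of planks}\label{sec:planks}

From now on we write
\[
m=d-k,\qquad b=d-\alpha,\qquad \beta=kb.
\]
The hypothesis of Theorem \ref{thm2} is then $0<b\le\min(m,k)$.

Let $G(s)$ be a smooth unit vector orthogonal to $\gamma'(s),\dots,\gamma^{(d-1)}(s)$. By differentiation, $\langle G^{(i)},\gamma^{(l)}\rangle$ is zero for $l\ge1$, $i+l<d$, and is nonzero for $i+l=d$. Hence $G,\dots,G^{(d-1)}$ is a basis of $\R^d$, and its first $m$ vectors span the kernel of $\pi_s$. For $\ell=(\ell_0,\dots,\ell_{d-1})$ with positive entries, define the plank
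\[
U(s,\ell)=\Big\{\sum_{i=0}^{d-1}y_iG^{(i)}(s):\ |y_i|\le\ell_i\Big\}.
\]
We call $\ell$ \emph{$\sigma$-admissible} if $\sigma\ell_i\le\ell_{i+1}\le\ell_i$ for all $i$. Taylor's formula gives
\begin{equation}\label{compare}
U(s',\ell)\subset CU(s,\ell)\qquad\text{if $\ell$ is $\sigma$-admissible and $|s-s'|\le\sigma$.}
\end{equation}

Let $\omega_i$ be the length of $[i,i+1]\cap[m-b,m]$, and put
\[
\varphi(\ell)=\prod_{i=0}^{d-1}\ell_i^{1-\omega_i}.
\]
This function is homogeneous of degree $\alpha$. For a measure $\nu$ and $J\in\cP(\sigma)$ we set
\[
\|\nu\|_J=\sup\big\{\nu(z+U(s_J,\ell))/\varphi(\ell):\ z\in\R^d,\ \ell\text{ is $\sigma$-admissible}\big\}.
\]

Fix a dyadic $\delta<1$ and a measure $\mu$ such that
\begin{equation}\label{class}
\operatorname{supp}\mu\subset B(0,2),\qquad \ma\le1,\qquad d\mu\le\delta^{-b}dz.
\end{equation}
Let $Q(\sigma)$ be the infimum of the numbers $A\ge1$ with the following property: for every $H>0$ there are Borel sets $B_J$, $J\in\cP(\sigma)$, such that
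\begin{equation}\label{defQ}
\big\|\mu|_{\R^d\setminus B_J}\big\|_J\le H,\qquad \sigma\sum_J\mu(B_J)\le AH^{-1/\beta}\|\mu\|.
\end{equation}

\begin{theorem}\label{thm:plank}
If $0<b\le\min(m,k)$ and $\mu$ satisfies \eqref{class}, then $Q(\delta)\le C_\epsilon\delta^{-\epsilon}$ for every $\epsilon>0$.
\end{theorem}

A $\sigma$-admissible plank lies in a ball of radius $C\ell_0$, and $\varphi(\ell)\ge(\sigma^d\ell_0)^\alpha$. Thus
\begin{equation}\label{trivial}
\|\mu\|_J\le C\sigma^{-d^2},\qquad Q(\sigma)\le C\sigma^{-d^2/\beta}.
\end{equation}
Let $\sigma\ge\delta$. Take sets $B_J$ for each dyadic $H\ge1$, empty if $H\ge C\sigma^{-d^2}$, and sort the points $z$ by the least $H$ for which $z\notin B_J$. For each $J$ this partitions $\R^d$ into $O(\log(1/\delta))$ sets $Z_{J,h}$, with $h\ge1$ dyadic, such that
\begin{equation}\label{layers}
\big\|\mu|_{Z_{J,h}}\big\|_J\le h,\qquad \sigma\sum_J\mu(Z_{J,h})\lesssim Q(\sigma)h^{-1/\beta}\|\mu\|.
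\end{equation}

To remove the factor $\delta^{-\epsilon}$ we use an estimate which decays with the frequency. It needs no restriction on $\alpha$.

\begin{theorem}\label{thm:decay}
Let $d(d-1)\le r<\infty$, $\lambda\ge2$, and let $\mu$ be supported in $B(0,1)$. Suppose that $f_s$ is a function on $\pi_s\R^d$ with Fourier support in $\{\lambda/2\le|\zeta|\le2\lambda\}$. Then, for $\epsilon>0$,
\[
\int\Big|\int_0^1f_s(\pi_sz)\,ds\Big|^rd\mu(z)\le C_\epsilon\lambda^{k-\alpha+\epsilon}\ma\int_0^1\|f_s\|_r^r\,ds.
\]
\end{theorem}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec:proofs}

Here we prove the estimates. Their sharpness is the subject of the next section.

\begin{proof}[Proof of \eqref{disc}]
We may assume that $\delta$ is dyadic and $\ma=1$. Replace $\mu$ by its average over translations of length at most $\delta$, and $B(y,\delta)$ by $B(y,2\delta)$. After dividing by a constant we have \eqref{class}.

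The sequence $\ell$ with $\ell_i=1$ for $i<m$ and $\ell_i=\delta$ for $i\ge m$ is $\delta$-admissible, and $\varphi(\ell)=\delta^k$. If $s\in J\in\cP(\delta)$, then by \eqref{compare} the set $B(0,2)\cap\pi_s^{-1}B(y,2\delta)$ is covered by $O(1)$ translates of $U(s_J,\ell)$. So the function
\[
f_{s,h}(y)=\delta^{-k}\pi_s(\mu|_{Z_{J,h}})(B(y,2\delta))
\]
satisfies $\|f_{s,h}\|_\infty\lesssim h$ and $\|f_{s,h}\|_1\lesssim\mu(Z_{J,h})$. Since $p-1=1/\beta$, \eqref{layers} gives $\int\|f_{s,h}\|_p^p\,ds\lesssim Q(\delta)\|\mu\|$. Now sum over $h$ and use Theorem \ref{thm:plank}.
\end{proof}

\begin{proof}[Proof of \eqref{main} for $p<p(k,\alpha)$]
Let $\ma=1$. Denote by $\mu_s^\lambda$ the Littlewood--Paley piece of $\pi_s\mu$ at dyadic frequency $\lambda\ge2$. The remaining low frequency piece is bounded and has $L^1$ norm $O(\|\mu\|)$. The kernel of the $\lambda$-th projection is dominated by a rapidly convergent sum of translates of $\lambda^k\chi_{B(0,1/\lambda)}$. Hence \eqref{disc} implies
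\[
\int_0^1\|\mu_s^\lambda\|_{p_0}^{p_0}\,ds\lesssim\lambda^\epsilon\|\mu\|,\qquad p_0=p(k,\alpha).
\]
Choose $r\ge d(d-1)$ with $r'<p$. By duality, H\"older's inequality and Theorem \ref{thm:decay},
\[
\int_0^1\|\mu_s^\lambda\|_{r'}^{r'}\,ds\lesssim\lambda^{(k-\alpha+\epsilon)r'/r}\|\mu\|.
\]
As $\alpha>k$, H\"older's inequality between these bounds gives $\int\|\mu_s^\lambda\|_p^p\,ds\lesssim\lambda^{-\eta}\|\mu\|$ for some $\eta>0$. We conclude by summing over $\lambda$.
\end{proof}

The second display alone gives \eqref{main} with $p=r'$ for every $\alpha>k$.

\begin{proof}[Proof of Corollary \ref{cor}]
Take $\gamma'(s)=(1,s,\dots,s^{d-1})$, so that $z\in\R^d$ corresponds to $P(s)=\langle z,\gamma'(s)\rangle$. The jet of $P$ at $s$ is the image of $\pi_sz$ under a uniformly invertible linear map. Give mass $\delta^k$, uniformly distributed, to the $\delta$-ball around each member of $\mathcal F$. The resulting measure has $\langle\mu\rangle_k\lesssim1$ and $\|\mu\|=\delta^k\#\mathcal F$. After a harmless dilation, \eqref{disc} with $C\delta$ in place of $\delta$ is the assertion.
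\end{proof}

\section{Upper bound for $p$}\label{sec:nec}

\begin{proposition}\label{nec}
Let $k\le\alpha<d$. There is a measure $\mu$ with $\ma<\infty$ for which the left side of \eqref{main} is infinite for all $p\ge p(k,\alpha)$, and for which \eqref{disc} fails if $p>p(k,\alpha)$ and $\epsilon$ is small.
\end{proposition}

\begin{proof}
Let $v=\lceil b\rceil\le m$. Let $\mathcal C\subset[0,1]$ be an Ahlfors regular set of dimension $v-b$, a single point if $v=b$. In the coordinates given by $G(0),\dots,G^{(d-1)}(0)$, let $\mu$ be the natural probability measure on
\[
[0,1]^{d-v}\times\mathcal C\times\{0\}^{v-1},
\]
dilated to fit in $B(0,1)$. Then $\ma<\infty$.

For $0<\sigma<1$ put $\ell_i=\sigma^{(i-m+v)_+}$. This is $\sigma$-admissible and $\ell_{d-v}=\sigma^k$. The support of $\mu$ is covered by $O(\ell_{d-v}^{b-v}\prod_{i<d-v}\ell_i^{-1})$ translates of $U(0,\ell)$. If $s\le\sigma$, then by \eqref{compare} each of them projects to a set of measure $O(\prod_{i\ge m}\ell_i)$. Therefore
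\[
|\pi_s(\operatorname{supp}\mu)|\lesssim\ell_{d-v}^{b-v}\prod_{i\ge d-v}\ell_i\prod_{i<m}\ell_i^{-1}=\sigma^{k(b-v)+kv}=\sigma^\beta.
\]
Taking $\sigma=s$ and using H\"older's inequality, we get $\|\pi_s\mu\|_p^p\gtrsim s^{-\beta(p-1)}$. This is not integrable when $p\ge1+1/\beta$.

If $\delta=\ell_{d-1}$, the same bound holds for the $\delta$-neighborhood of $\pi_s(\operatorname{supp}\mu)$. So the left side of \eqref{disc} is at least $c\,\sigma^{1-\beta(p-1)}$, which is a negative power of $\delta$ when $p>1+1/\beta$.
\end{proof}

\section{Proof of Theorem \ref{thm:plank}}\label{sec:ind}

Each step of the induction reduces to an incidence problem for the moment curve in a space of dimension at most $d$. We treat that problem first.

Let $1\le u\le d-1$, $n=u+1$, $q=u(u+1)$, and $\Gamma(t)=(1,t,\dots,t^u/u!)\in\R^n$. For dyadic $K$ and $J\in\cP(1/K)$ with left endpoint $t_J$, put
\[
R_J=\Big\{\sum_{i=0}^uy_i\Gamma^{(i)}(t_J):\ |y_i|\le K^{u-i}\Big\},\qquad |R_J|\sim K^{q/2}.
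\]
Let $\T_J$ be a finite family of translates of $C_0R_J$ with overlap at most $C_0$, where $C_0$ is a fixed constant. Let $\T$ be the disjoint union of these families, and
\[
g_I=\sum_{J\subset I}\sum_{T\in\T_J}\chi_T,\qquad g=g_{[0,1]}.
\]
For a parallelotope $T$ with center $z_T$, in any dimension, $\|\cdot\|_T$ is the norm whose unit ball is $T-z_T$. We write $w_T(z)=(1+\|z-z_T\|_T)^{-10d}$. Dilates of $T$ are taken about $z_T$.

\subsection{\it Multilinear estimates}
We use the following consequence of the finiteness criterion in \cite{BCCT} and of \cite[Theorem 1.2]{BBFL}. Let $V_1,\dots,V_{M_0}$ be $i$-dimensional subspaces of $\R^n$, and suppose that $\tau=\frac n{M_0(n-i)}\le1$ and
\begin{equation}\label{BL}
\dim V\le\tau\sum_{\iota=1}^{M_0}\dim\big(V/(V\cap V_\iota)\big)\qquad\text{for all subspaces }V.
\end{equation}
If $\mathbb S_\iota$ is a finite family of $\rho$-neighborhoods of affine $i$-planes with directions sufficiently close to $V_\iota$, then
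\begin{equation}\label{KBL}
\int_{[-1,1]^n}\prod_\iota\Big(\sum_{S\in\mathbb S_\iota}\chi_S\Big)^\tau\le C_\epsilon\rho^{n-\epsilon}\prod_\iota(\#\mathbb S_\iota)^\tau.
\end{equation}
We fix $M_0=d^3$. The passage through successive scales in the next proof is modeled on the ball inflation of \cite{BDG}.

\begin{lemma}\label{multi}
Let $D\le K$ be dyadic, and let $I_1,\dots,I_{M_0}\in\cP(1/D)$ be distinct and pairwise nonadjacent. If $\nu(B(z,\rho))\le\rho^a$ for all $z$ and $1\le\rho\le K^u$, then
\[
\int\prod_\iota g_{I_\iota}^{1/M_0}\,d\nu\le C_{D,\epsilon}K^{au/2+\epsilon}\,\#\T.
\]
\end{lemma}

\begin{proof}
Let $1\le i\le u$, and let $V(t)$ be the span of $\Gamma(t),\dots,\Gamma^{(i-1)}(t)$. We check \eqref{BL} for $V_\iota=V(t_\iota)$ with distinct $t_\iota$. Identify $\R^n$ with the polynomials in $x$ of degree at most $u$ so that $\Gamma(t)$ becomes $(x-t)^u$. Then $V(t)$ consists of the multiples of $(x-t)^{n-i}$. The Wronskian of a basis of $V$ has at most $n^2$ zeros, and at any other point $t$ we have $\dim(V/(V\cap V(t)))=\min(\dim V,n-i)$. If $0<\dim V<n$, the right side of \eqref{BL} is therefore at least
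\[
\Big(1-\frac1n\Big)\frac{n\dim V}{\max(\dim V,n-i)}\ge\dim V.
\]
For $V=\R^n$ there is equality. By compactness we can split each $I_\iota$ into $O_D(1)$ pieces, on each choice of which \eqref{KBL} applies. Hence \eqref{KBL} holds, with a constant depending on $D$, for all directions $V(t)$, $t\in I_\iota$.

For a dyadic cube $\fq$, let $N(\fq)$ be the geometric mean over $\iota$ of the number of planks which belong to some $\T_J$, $J\subset I_\iota$, and meet $\fq$. Put
\[
X_i=\sum_{\fq\text{ of side }K^{u-i}}N(\fq)\,\nu(\fq)^{(i+1)/n},\qquad 0\le i\le u.
\]
The integral in the lemma is at most $X_u$. For $i\ge1$, each plank in $\T_J$ lies in the $CK^{u-i}$-neighborhood of a translate of $V(t_J)$. So, if $\fq'$ has side $K^{u-i+1}$ and $\fq$ runs over its subcubes of side $K^{u-i}$, \eqref{KBL} gives
\[
\sum_\fq N(\fq)^{n/(n-i)}\lesssim K^\epsilon N(\fq')^{n/(n-i)}.
\]
We also have $\sum_\fq\nu(\fq)^{(i+1)/i}\lesssim K^{a(u-i)/i}\nu(\fq')$. H\"older's inequality now yields $X_i\lesssim K^{\epsilon+a(u-i)/n}X_{i-1}$. Each plank meets $O(1)$ cubes of side $K^u$, so $X_0\lesssim K^{au/n}\#\T$. Since $\sum_{i=0}^u(u-i)/n=u/2$, the lemma follows.
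\end{proof}

\subsection{\it Decoupling}
The theorem of Bourgain, Demeter and Guth \cite{BDG} states the following. If $f_\tau$, $\tau\in\cP(1/D_1)$, are functions on $\R^u$ with Fourier support in the $CD_1^{-u}$-neighborhood of $\{(t,\dots,t^u):t\in\tau\}$, then
\begin{equation}\label{BDG}
\Big\|\sum_\tau f_\tau\Big\|_q^q\le C_\epsilon D_1^\epsilon\Big(\sum_\tau\|f_\tau\|_q^2\Big)^{q/2}.
\end{equation}
By Fubini's theorem and Minkowski's inequality, the functions may depend on additional variables. The next lemma is a form of refined decoupling \cite{GIOW}. The passage from the curve to the cone is that of Pramanik and Seeger \cite{PS}.

\begin{lemma}\label{dec}
Let $E$ be large in terms of $\epsilon$. For $J$ in a subset of $\cP(1/K)$, suppose that $F_J$ has Fourier support in
\begin{equation}\label{box}
\big\{\zeta:\ |\langle\Gamma^{(i)}(t_J),\zeta\rangle|\le CK^{i-u}\ \ (0\le i\le u),\quad|\zeta_u|\ge1/E\big\},
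\end{equation}
and that $m_J>0$ satisfies $m_J(z+y)\le(1+\|y\|_{E^2R_J})^{10d}m_J(z)$ for all $z,y$. Then
\[
\int\Big|\sum_JF_J\Big|^q\Big(\sum_Jm_J\Big)^{1-q/2}\lesssim K^\epsilon E^C\sum_J\int|F_J|^qm_J^{1-q/2}.
\]
\end{lemma}

\begin{proof}
Let $D_1$ be a large dyadic constant, and assume $E\ge D_1^u$. A smooth partition of unity in $\zeta_u$ with $O(E^2)$ terms reduces us to the case $1\le\zeta_u/\varsigma\le1+D_1^{-u}$, for some $\varsigma$ with $|\varsigma|\gtrsim1/E$. Indeed, the kernels of these cutoffs live at scale $O(E^2)$ in the direction $\Gamma^{(u)}$, so they act boundedly on $L^q(m_J^{1-q/2})$.

For a dyadic interval $\tau$, let $F_\tau$ and $m_\tau$ be the sums over $J\subset\tau$. Suppose that $\rho=|\tau|\ge ED_1^u/K$, and use the frequency coordinates
\[
\xi_i=\varsigma^{-1}\rho^{i-u}\langle\Gamma^{(i)}(t_\tau),\zeta\rangle,\qquad 0\le i\le u.
\]
If $t_J=t_\tau+\rho t$, then on the Fourier support of $F_J$ we have $\xi_i=(-t)^{u-i}/(u-i)!+O(D_1^{-u})$. This follows by expanding the polynomial $\langle\Gamma(\cdot),\zeta\rangle$ at $t_J$.

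Tile $\R^n$ by translates $\Delta$ of the box dual to $\{|\xi_i|\le D_1^{-u}\}$, with centers $z_\Delta$. Then $\Delta-z_\Delta\subset CE^2R_J$ for all $J\subset\tau$. Let $\eta_\Delta\ge\chi_\Delta$ be a Schwartz function adapted to $\Delta$, with Fourier support in $\{|\xi_i|\le CD_1^{-u}\}$. Let $\tau'$ run over the $D_1$ children of $\tau$, omitting those which contain no $J$ from our subset. By \eqref{BDG} and H\"older's inequality,
\[
\int_\Delta|F_\tau|^q\le C_\epsilon D_1^\epsilon\,m_\tau(z_\Delta)^{q/2-1}\sum_{\tau'}m_{\tau'}(z_\Delta)^{1-q/2}\|\eta_\Delta F_{\tau'}\|_q^q.
\]
By the hypothesis on the weights, $m_\tau\sim m_\tau(z_\Delta)$ on $\Delta$, and
$\sum_\Delta|\eta_\Delta|^qm_{\tau'}(z_\Delta)^{1-q/2}\lesssim m_{\tau'}^{1-q/2}$. The constants here do not depend on $D_1$. Thus, if $D_1$ is large enough,
\[
\int|F_\tau|^qm_\tau^{1-q/2}\le D_1^{2\epsilon}\sum_{\tau'}\int|F_{\tau'}|^qm_{\tau'}^{1-q/2}.
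\]
We iterate this until $|\tau|<ED_1^u/K$. Each remaining $\tau$ contains at most $E^2$ intervals $J$, and the triangle inequality finishes the proof.
\end{proof}

\subsection{\it An incidence estimate}
Let $v,l$ be integers and $\theta$ a real number with
\begin{equation}\label{param}
1\le v,l\le k,\qquad u=v+l-1,\qquad 0<\theta\le1,\qquad b':=v-1+\theta\le b.
\end{equation}
Put
\[
e=\theta u+\sum_{i=1}^{v-1}(u-i)=b'l+\theta(v-1)+\tfrac12(v-1)(v-2).
\]
For $T\in\T$, let $T^+$ be obtained by stretching $T$ by the factor $E$ along its shortest edge $\Gamma^{(u)}$. Define
\[
g^+=E^{-1}\sum_{T\in\T}w_{T^+},\qquad g^*=\sum_{T\in\T}w_{E^2T}.
\]

\begin{proposition}\label{inc}
Assume \eqref{param}. Let $1\le M\le K$, and let $E\le K^\epsilon$ be large in terms of $\epsilon$. Suppose that $\nu(B(z,\rho))\le\rho^{n-b'}$ for $1\le\rho\le K^u$. Let $X$ be the set of points at which $g\ge M$ and one of the following holds, where $c_0>0$ is a small constant:
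\begin{enumerate}
\item[(a)] $M\ge K^{1/2}/2$, $g^+\le c_0M$ and $g^*\le E^{4d}M$;
\item[(b)] $M\le K^{1/2}$, and $g_I\ge M/(2D)$ for at least $2M_0$ intervals $I\in\cP(1/D)$;
\item[(c)] $M\le K^{2\epsilon}$.
\end{enumerate}
Then
\begin{equation}\label{eq:inc}
M\nu(X)\le C_{D,\epsilon}K^{C\epsilon}(K/M)^\beta K^{q/2-e}\,\#\T.
\end{equation}
\end{proposition}

\begin{proof}
We may treat the three cases separately. Note that $b'\max(v,l)\le\beta$.

(c) A plank is covered by $O(K^{l(l+1)/2})$ balls of radius $K^{v-1}$. Since
\[
\tfrac12l(l+1)+(v-1)(n-b')=q/2-e+b'l,
\]
we get $M\nu(X)\le\sum_T\nu(T)\lesssim K^{q/2-e+\beta}\#\T$. This gives \eqref{eq:inc} because $M\le K^{2\epsilon}$.

(b) At each point, $M_0$ of the intervals in question are pairwise nonadjacent. By Lemma \ref{multi}, $M\nu(X)\lesssim_DK^{q/2-b'u/2+\epsilon}\#\T$. Since $\theta v\le b'$,
\[
e-b'u/2=\tfrac12b'(l-1)+\tfrac12\theta v\le\beta/2.
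\]
As $K^{1/2}\le K/M$, we obtain \eqref{eq:inc}.

(a) For $T\in\T_J$ choose a Schwartz function $\phi_T\ge\chi_T$ adapted to $T$, whose Fourier support obeys the upper bounds in \eqref{box}. Let $\phi_T^\circ$ be the result of applying the multiplier $\eta(E\zeta_u)$ to it, where $\eta\in C_c^\infty(\R)$ is real, even and equal to $1$ on $[-1,1]$. Then $|\phi_T^\circ|\lesssim E^{-1}w_{T^+}$. Put
\[
F_J=\sum_{T\in\T_J}(\phi_T-\phi_T^\circ),\qquad m_J=\sum_{T\in\T_J}w_{E^2T},\qquad F=\sum_JF_J.
\]
These satisfy the hypotheses of Lemma \ref{dec}, and $|F_J|\lesssim m_J\lesssim E^C$. On $X$ we have $F\ge g-Cg^+\ge M/2$. The Fourier support of $F$ is bounded, $g^*$ is slowly varying at unit scale, and unit balls have $\nu$-measure at most $1$. Hence
\[
M^q(E^{4d}M)^{1-q/2}\nu(X)\lesssim\int|F|^q(g^*)^{1-q/2}dz\lesssim K^\epsilon E^C\sum_J\int m_J^{q/2+1}\lesssim K^{q/2+C\epsilon}\#\T.
\]
That is, $M\nu(X)\lesssim K^{C\epsilon}(K/M)^{q/2}\#\T$. To deduce \eqref{eq:inc} it suffices to compare the exponents at $M=K$ and at $M=K^{1/2}$. The first comparison is $e\le q/2$, which is clear. The second follows from
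\begin{equation}\label{numer}
2e-q/2\le b'\max(v,l).
\end{equation}
Both sides of \eqref{numer} are affine in $\theta$. At $\theta=1$ the left side is
\[
vl+\tfrac12v(v-1)-\tfrac12l(l-1).
\]
This is at most $vl$ if $l\ge v$. For $l\le v$ it increases with $l$, and so is at most $v^2$. At $\theta=0$, the numbers $e$ and $b'$ are those for $\theta=1$ with $v-1$ in place of $v$, while $q$ is larger. This proves \eqref{numer}.
\end{proof}

The bound $v\le k$ used in case (a) is the only place where we need $\alpha\ge d-k$.

\subsection{\it The induction quantity}
Fix a small $\epsilon$ with $1/\epsilon\in\mathbb N$, and put $\Lambda_N=\delta^{-\epsilon^N}$. Choose a dyadic $D$ with $4M_0\le D^{\epsilon^{6k+7}}$.

By \eqref{compare}, $Q(\sigma)\lesssim Q(\sigma')$ if $\sigma'\le\sigma$. To see this, use for each $J\in\cP(\sigma)$ the set $B_{J'}$, $J'\subset J$, of least measure. Also, \eqref{class} persists when $\delta$ decreases. So we may assume that $\delta$ is as small as we wish and that $\Lambda_N$ is a power of $D$ for $0\le N\le6k+6$. We shall prove that
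\begin{equation}\label{claim}
Q(\sigma)\le A(\sigma):=(\delta\sigma)^{-C_1\epsilon}
\end{equation}
for all powers $\sigma$ of $1/D$ in $[\delta,1]$, where $C_1$ is large and independent of $\epsilon$. This implies Theorem \ref{thm:plank}. For $\sigma\ge\delta^\epsilon$, \eqref{claim} follows from \eqref{trivial}. We now let $\sigma<\delta^\epsilon$ and assume \eqref{claim} for all larger scales.

For each $J\in\cP(\sigma)$ and each $\ell$, tile $\R^d$ by disjoint half-open translates of $U(s_J,\ell)$. A tile $T$ is \emph{$H$-heavy} if $\mu(T)>H\varphi(\ell)$. Put
\[
S(\ell,H)=\sigma\sum_{J\in\cP(\sigma)}\ \sum_{T\text{ $H$-heavy}}\mu(T)\le\|\mu\|.
\]

\begin{lemma}\label{easy}
Let $K>1$ be a power of $D$ with $K\sigma\le1$, and let $\ell'$ be $K\sigma$-admissible. Suppose that for each $i$ either $\ell_i'=\ell_i$, or $\ell_i'\le\ell_i$ and $\omega_i=0$, or $\ell_i'\ge\ell_i$ and $\omega_i=1$. Then $S(\ell,H)\lesssim A(K\sigma)H^{-1/\beta}\|\mu\|$.
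\end{lemma}

\begin{proof}
Let $J\subset I\in\cP(K\sigma)$. By \eqref{compare}, a tile is covered by $O(\varphi(\ell)/\varphi(\ell'))$ translates of $U(s_I,\ell')$. Take the sets $B_I$ of \eqref{defQ} at scale $K\sigma$ and level $cH$, with $c$ small. Then every $H$-heavy tile has at least half of its mass in $B_I$.
\end{proof}

\subsection{\it Normalization of planks}
Let $i_*=\lfloor m-b\rfloor$. Then $\omega_i=0$ for $i<i_*$ and for $i\ge m$, while $\omega_{i_*}>0$ and $\omega_i=1$ for $i_*<i<m$. Given a $\sigma$-admissible $\ell$ with dyadic entries, put $L=\ell_{i_*}$ and replace $\ell_i$ by
\[
L\quad(i<i_*),\qquad\min(L,\ell_m\sigma^{i-m})\quad(i\ge i_*).
\]
This only shrinks entries with $\omega_i=0$ and enlarges entries with $\omega_i=1$. The new sequence has the form
\begin{equation}\label{std}
\ell_i=L\quad(i<i_0),\qquad\ell_i=\ell_m\sigma^{i-m}\quad(i\ge i_0),
\end{equation}
where $i_0\in[i_*,m]$ is the least index for which the second formula applies. Its \emph{gap} is $\fg=\ell_{i_0}/(\sigma L)\in[1,1/\sigma]$. When $i_0=i_*$ we have $\fg=1/\sigma$.

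The intervals $(\Lambda_{N+3k+2},\Lambda_N)$ for $N=2$ and $N=3k+4$ are disjoint. Choose one of these two values of $N$ for which $\fg$ is outside the interval, and set
\[
E_j=\Lambda_{N+3(d-j)}\quad(m\le j\le d),\qquad K_*=E_m^\epsilon,\qquad\kappa=K_*^{-\epsilon}.
\]
Thus $E_j=E_{j+1}^{\epsilon^3}$ and $E_d\le\sigma^{-\epsilon}$, and either $\fg\ge E_d$ or $\fg\le\kappa^{-1}$. In the latter case $i_0>i_*$, and we multiply $L$ by $\fg$. This increases $\varphi$ by at most $\kappa^{-d}$, and it produces a sequence of the form \eqref{std} with $i_0-1$ in place of $i_0$ and with gap $1/\sigma$.

We call a sequence \eqref{std} with $\fg\ge E_d$ \emph{standard}. It suffices to show that, for standard $\ell$ and all $H>0$,
\begin{equation}\label{goal}
S(\ell,H)\le\kappa^{C_1-C}\mathcal B(H),\qquad\text{where }\ \mathcal B(H):=A(\sigma)H^{-1/\beta}\|\mu\|
\end{equation}
and $C$ is independent of $C_1$.

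Indeed, \eqref{defQ} with $A=A(\sigma)$ is trivial for $H\le C$. For larger $H$, admissible planks with $\ell_0\le\delta$ or $\ell_{d-1}\ge1$ have measure at most $H\varphi(\ell)$, by \eqref{class}. Up to bounded factors there are $O(\log^d(1/\delta))$ other admissible sequences. For each of them remove the $c\kappa^dH$-heavy tiles of the associated standard sequence, and let $B_J$ be the union of the removed tiles. The first inequality of \eqref{defQ} then holds by the covering just described. The second follows from \eqref{goal} if $C_1$ is large and $\delta$ is small.

Fix a standard $\ell$, and observe that $A(K_*\sigma)=\kappa^{C_1}A(\sigma)$. If $i_0=m$, divide $\ell_i$ by $K_*^{d-1-i}$ for $i\ge m$. Because of the gap, the result is $K_*\sigma$-admissible, and Lemma \ref{easy} gives \eqref{goal}. So we assume $i_0<m$.

We now enlarge the planks one edge at a time. Put $\ell^d=\ell$. For $j=d-1,\dots,m$, let $\ell^j$ be $\ell^{j+1}$ with its $j$-th entry multiplied by $E_j$. With a small constant $c_1$, set
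\[
H_j=(c_1\kappa)^{d-j}H,\qquad S_j=S(\ell^j,H_j).
\]
If we multiply the entries $\ell_i^m$, $i_0<i<m$, by $K_*^{i-i_0}$, we obtain a $K_*\sigma$-admissible sequence. So Lemma \ref{easy} gives $S_m\le\kappa^{C_1-C}\mathcal B(H)$. Hence \eqref{goal} will follow from
\begin{equation}\label{step}
S_{j+1}\le C\kappa^{-1}S_j+\kappa^{C_1-C}\mathcal B(H_{j+1}),\qquad m\le j\le d-1.
\end{equation}

Fix $j$. In the rest of this section we write $\ell,H,S,E$ for $\ell^{j+1},H_{j+1},S_{j+1},E_j$. For a tile $T$ of $\ell$, let $T^+$ be the concentric plank with edges $\ell^j$. We call an $H$-heavy tile \emph{sharp} if
\[
\int w_{T^+}d\mu\le\kappa E\mu(T).
\]

Suppose that $T$ is heavy but not sharp. The tiles of $\ell^j$ which are not $H_j$-heavy contribute at most $CH_jE\varphi(\ell)\le\frac12\kappa E\mu(T)$ to this integral. So the $H_j$-heavy ones contribute at least $\frac12\kappa E\mu(T)$. For each $J$ we have $\sum_Tw_{T^+}\lesssim E$. It follows that the tiles which are not sharp contribute $O(\kappa^{-1}S_j)$ to $S$.

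For an interval $I$, let $\T^I$ be the family of sharp tiles associated with the intervals $J\subset I$, and put
\[
f_I=\sum_{T\in\T^I}\chi_T,\qquad f_I^+=E^{-1}\sum_{T\in\T^I}w_{T^+},\qquad f_I^*=\sum_{T\in\T^I}w_{E^2T}.
\]
When $I$ runs over $\cP(K\sigma)$, for any dyadic $K$, we have
\begin{equation}\label{sums}
\sigma\sum_I\varphi(\ell)\,\#\T^I\le\frac SH,\qquad\sigma\sum_I\int f_I^+d\mu\le\kappa S,\qquad\sigma\sum_I\int f_I^*d\mu\lesssim E^{2d}S.
\end{equation}
For the last inequality, decompose the integral of $w_{E^2T}$ into tiles $T'$, and note that either $T'$ is heavy or $\mu(T')\le\mu(T)$.

\subsection{\it Rescaling of measure}
Put $K^-=E^{1/\epsilon}$ and $K^+=E^{1/\epsilon^2}=E_{j+1}^\epsilon$. Let $K\in[K^-,K^+]$ be a power of $D$, and let $I\in\cP(K\sigma)$. We rescale the directions $i_0,\dots,j$ and freeze the others. Set
\[
v=m-i_0,\qquad l=j-m+1,\qquad u=j-i_0,\qquad\theta=\omega_{i_0}.
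\]
Since $v\le\lceil b\rceil\le k$, the conditions \eqref{param} hold.

For $1\le\rho\le K^u$, let $\ell[\rho]$ be $\ell$ with the entries $\ell_i$, $i_0\le i\le j$, multiplied by $\rho K^{i-j}$. This sequence is $K\sigma$-admissible. At the pair $(i_0-1,i_0)$ this follows from $\fg\ge K^d$, and at the pair $(j,j+1)$ from $E_{j+1}\ge K^d$. At the other pairs it is clear. Moreover,
\begin{equation}\label{phis}
\varphi(\ell[\rho])=\rho^{n-b'}\varphi(\ell[1]),\qquad\varphi(\ell)=K^{q/2-e}\varphi(\ell[1]).
\end{equation}

Introduce coordinates by $z=\sum_iy_i\,\ell[1]_i\,G^{(i)}(s_I)$. Write $\bar z=(y_{i_0},\dots,y_j)\in\R^n$, and let $z'$ denote the remaining coordinates. If $s_J=s_I+K\sigma t$, Taylor's formula shows that in the coordinates $(\bar z,z')$
\[
\ell_iG^{(i)}(s_J)=\big(K^{j-i}\Gamma^{(i-i_0)}(t),\,0\big)+O(K^dE_{j+1}^{-1}+K^d\sigma),\qquad i_0\le i\le j.
\]
The error is $O(1/E)$. For the other indices, $\ell_iG^{(i)}(s_J)=O(1)$ by the admissibility of $\ell[1]$. Hence a tile $T\in\T^I$ is contained in a translate of $C(R\times[-1,1]^{d-n})$, where $R$ is the model plank associated with $t$. The two bodies are convex, symmetric and of comparable volume, so the reverse inclusion holds with another constant. The same is true of $T^+$ and the stretched model plank.

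Now confine $z'$ to a unit cube, and call the resulting set a slice. Each tile meets $O(1)$ slices. To a tile $T$ which meets a given slice, assign the translate $\bar T$ of $C_0R$ with center $\bar z_T$. These planks form a family $\T$ as at the beginning of this section. For $z$ in the slice,
\begin{equation}\label{transfer}
\chi_T(z)\le\chi_{\bar T}(\bar z),\qquad g^+(\bar z)\lesssim f_I^+(z),\qquad g^*(\bar z)\lesssim f_I^*(z).
\end{equation}
Finally, let $Z_{I,h}$ be as in \eqref{layers} at scale $K\sigma$. Restrict $\mu$ to the part of $Z_{I,h}$ in the slice, push it forward by $z\mapsto\bar z$, and divide by $Ch\varphi(\ell[1])$. By \eqref{layers} and \eqref{phis}, the resulting measure $\nu$ satisfies the hypothesis of Proposition \ref{inc}.

\subsection{\it Proof of \eqref{step}}
Fix $z$ and $I_0\in\cP(K^+\sigma)$. Starting from $I_0$, pass repeatedly from an interval $I$ to one of its $D$ children $I'$ for which $f_{I'}(z)$ is largest. Stop as soon as $I\in\cP(K\sigma)$ satisfies
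\[
\text{(a$'$)}\quad f_I(z)\ge K^{1/2},\qquad\text{or else}\qquad\text{(b$'$)}\quad f_I(z)>4M_0\max_{I'}f_{I'}(z),
\]
and do not go below $K=K^-$. In case (b$'$), at least $2M_0$ children satisfy $f_{I'}(z)\ge f_I(z)/(2D)$.

Each step loses a factor of at most $4M_0$. By the choice of $D$, the total loss is at most $\Lambda_{6k+7}\le\kappa^{-1/2}$. So if we stop at $I$, then $f_{I_0}(z)\le\kappa^{-1/2}f_I(z)$. If we never stop, then
\[
\text{(c$'$)}\quad f_{I_0}(z)\le\kappa^{-1/2}K^-\le(K^+)^{2\epsilon},
\]
and we take $I=I_0$. Let $X_I$ be the set of points $z$ which select $I$. The contribution of the sharp tiles to $S$ is at most
\begin{equation}\label{sharp}
\kappa^{-1/2}\sum_K\sigma\sum_{I\in\cP(K\sigma)}\int_{X_I}f_I\,d\mu.
\end{equation}

First discard the points of $X_I$ at which $f_I^+>\kappa^{1/4}f_I$ or $f_I^*>E^{3d}f_I$. By \eqref{sums}, their contribution to \eqref{sharp} is at most
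\[
C\kappa^{-1/2}\log(1/\delta)\,(\kappa^{3/4}+E^{-d})S\le S/4.
\]
Divide the remaining points with $f_I>0$ into sets $X_{I,h,M}\subset Z_{I,h}$ on which $M\le f_I<2M$. Here $M$ is dyadic, and $M\le K$ since the tiles for a given $J$ are disjoint.

By \eqref{transfer}, the alternatives (a$'$), (b$'$), (c$'$) imply (a), (b), (c) of Proposition \ref{inc} in each slice. We apply that proposition, sum over the slices and use \eqref{phis}. This gives
\[
M\mu(X_{I,h,M})\lesssim K^{C\epsilon}h\,(K/M)^\beta\varphi(\ell)\,\#\T^I.
\]
Let $Y=\sigma\sum_IM\mu(X_{I,h,M})$. By the first inequality in \eqref{sums},
\[
Y\lesssim K^{C\epsilon}(K/M)^\beta\,\frac hH\,S.
\]
On the other hand, \eqref{layers} and the induction hypothesis give
\[
Y\lesssim\frac MK\,A(K\sigma)h^{-1/\beta}\|\mu\|=K^{-C_1\epsilon}\,\frac MK\Big(\frac Hh\Big)^{1/\beta}\mathcal B(H).
\]
In the geometric mean of these bounds with weights $\frac1{1+\beta}$ and $\frac\beta{1+\beta}$, both $h$ and $M$ cancel. Since $K^{-\epsilon}\le\kappa$ and $C_1$ is large, we get
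\[
Y\lesssim S^{\frac1{1+\beta}}\big(\kappa^{C_1-C}\mathcal B(H)\big)^{\frac\beta{1+\beta}}.
\]
There are $O(\log^3(1/\delta))$ triples $(K,h,M)$. By Young's inequality, \eqref{sharp} is therefore at most $S/2+\kappa^{C_1-C}\mathcal B(H)$. Adding the tiles which are not sharp and absorbing $S/2$, we obtain \eqref{step}. This proves Theorem \ref{thm:plank}.\qed

\section{Proof of Theorem \ref{thm:decay}}\label{sec:decay}

Iterated decoupling of the following kind appears in \cite{PS,KLO,GGW}. We give the argument in the form we need.

Apply Lemma \ref{dec} with $m_J=1$ and with $E$ a large constant. Then interpolate with the trivial $L^\infty$ bound, using smooth multipliers adapted to the boxes \eqref{box}. For $r\ge u(u+1)$ this gives
\begin{equation}\label{decr}
\Big\|\sum_JF_J\Big\|_r^r\lesssim K^{r-1-\frac{u(u+1)}2+\epsilon}\sum_J\|F_J\|_r^r
\end{equation}
whenever $F_J$ has Fourier support in \eqref{box} with $|\zeta_u|\sim1$. By Fubini's theorem, the functions may depend on additional variables.

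The functionals $\langle G^{(i)}(s),\zeta\rangle$, $m\le i<d$, are coordinates on $\pi_s\R^d$. Decompose $f_s$ smoothly according to their dyadic sizes $a_i\ge1$, where $a_i=1$ stands for size $O(1)$. There are $O(\log^k\lambda)$ pieces, and the multipliers are uniformly bounded on $L^r$. We consider one piece, still denoted by $f_s$. We have $\max_ia_i\sim\lambda$, and we put $a_i=1$ for $i<m$.

Let $\chi\ge1$ on $B(0,1)$ be a Schwartz function with Fourier support in a small ball, and put $F_s(z)=\chi(z)f_s(\pi_sz)$. Then $\|F_s\|_r\lesssim\|f_s\|_r$. On the Fourier support of $F_s$,
\begin{equation}\label{type}
|\langle G^{(i)}(s),\zeta\rangle|\lesssim a_i\ \text{ for all }i,\qquad|\langle G^{(i)}(s),\zeta\rangle|\sim a_i\ \text{ if }a_i>1.
\end{equation}
Put $F_J=|J|^{-1}\int_JF_s\,ds$ and $N(\sigma)=\sigma\sum_{J\in\cP(\sigma)}\|F_J\|_r^r$. By Jensen's inequality, $N$ is nonincreasing and $N(\sigma)\lesssim\int\|f_s\|_r^rds$. Since the frequencies are $O(\lambda)$,
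\[
\int|F_{[0,1]}|^rd\mu\lesssim\lambda^b\ma N(1).
\]
As $b-m=k-\alpha$, it remains to show that $N(1)\lesssim\lambda^{-m+C\epsilon}\int\|f_s\|_r^rds$.

For $0<\sigma\le1$, let $j=j(\sigma)$ be the largest index in $[m,d-1]$ which maximizes $a_j\sigma^j$. Let $i_0(\sigma)$ be the least $i\in[0,m)$ with $a_j\sigma^{j-i}\ge1$, and let $i_0(\sigma)=m$ if there is none. Both indices are monotone in $\sigma$. Put
\[
V(\sigma)=\prod_{i<m}\max(1,a_j\sigma^{j-i}).
\]
Then $V(1)\sim\lambda^m$, and $V(\sigma)\sim1$ for $\sigma\le1/\lambda$.

Fix a dyadic $K\sim\lambda^\epsilon$. Call a power $\sigma<1$ of $1/K$ \emph{good} if
\[
K^{d+2}\sigma\le1,\qquad j(\sigma)=j(K^{d+2}\sigma),\qquad i_0(\sigma)=i_0(K\sigma).
\]
All but $O(d^2)$ powers are good. We claim that for good $\sigma$
\begin{equation}\label{onestep}
N(K\sigma)\lesssim K^\epsilon\frac{V(\sigma)}{V(K\sigma)}N(\sigma).
\end{equation}
For the other $\sigma$ the same inequality holds with an extra factor $K^{d^2}$, by the monotonicity of $N$. Multiplying these $O(1/\epsilon)$ inequalities down to $\sigma\le1/\lambda$ gives the required bound for $N(1)$.

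If $i_0=m$, then \eqref{onestep} is trivial. Otherwise let $u=j-i_0$ and $I\in\cP(K\sigma)$. For $\zeta$ in the Fourier support of $F_s$, $s\in I$, consider
\[
P(t)=a_j^{-1}(K\sigma)^{-u}\big\langle G^{(i_0)}(s_I+K\sigma t),\zeta\big\rangle,\qquad 0\le t\le1.
\]
By the definitions of $j$ and $i_0$, we have $a_l\le a_j\sigma^{j-l}$ for $i_0\le l\le j$, and $a_j>1$. So at the point $t$ corresponding to $s$, \eqref{type} gives
\[
|P^{(i)}(t)|\lesssim K^{i-u}\quad(0\le i\le u),\qquad|P^{(u)}(t)|\sim1.
\]
The index $j$ is also a maximizer at the scale $K^{d+2}\sigma$. Hence Taylor's formula at $s$ shows that on $[0,1]$
\[
|P^{(u+1)}|\lesssim a_j^{-1}\Big(\sum_{j<l<d}a_l(K\sigma)^{l-j}+\lambda(K\sigma)^{d-j}\Big)\lesssim K^{-d-1}.
\]
The Taylor polynomial of $P$ of degree $u$ at $0$ therefore obeys the same bounds as $P$. This polynomial is $\langle\Gamma(\cdot),\xi\rangle$ with $\xi=(P(0),\dots,P^{(u)}(0))$, and $\zeta\mapsto\xi$ is a linear map onto $\R^{u+1}$. In the variable $\xi$, the Fourier supports of the functions $F_J$, $J\subset I$, $J\in\cP(\sigma)$, thus lie in the boxes \eqref{box}, with $|\xi_u|\sim1$. Since $F_I=K^{-1}\sum_{J\subset I}F_J$, \eqref{decr} gives
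\[
N(K\sigma)\lesssim K^{\epsilon-u(u+1)/2}N(\sigma).
\]
Finally, $V(K\sigma)/V(\sigma)=\prod_{i_0\le i<m}K^{j-i}\le K^{u(u+1)/2}$. This proves \eqref{onestep}, and with it Theorem \ref{thm:decay}.\qed

\end{document}
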